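# Capacitated Facility Location Below Three by Non-Oblivious Local Search

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time 2.96-approximation for metric facility location with hard capacities, where capacities and opening costs are arbitrary. The best previous ratio was $5+\varepsilon$ (Bansal, Garg and Gupta, 2012), and no ratio below 3 was known even for uniform capacities or for uniform opening costs. Following the $k$-median algorithm of Cohen-Addad, Gupta, Hu, Oh and Saulpic, we run local search on a potential that rewards a solution for having backups. In our setting the backup is idle capacity.

## 1. Introduction

An instance of *capacitated facility location* (CFL) has a set $F$ of $m$ facilities, a set of $n$ clients, and a metric $d$ on these points. Facility $i$ has an opening cost $f_i\ge 0$ and an integer capacity $u_i$. A solution opens a set $S\subseteq F$ and assigns each client $j$ to some $\sigma(j)\in S$, with at most $u_i$ clients at each $i$. Its cost is $f(S)+\sum_j d(j,\sigma(j))$, where $f(S)=\sum_{i\in S}f_i$. We may assume $1\le u_i\le n$ and $\sum_i u_i\ge n$.

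### Previous results

Pál, Tardos and Wexler [17] gave the first constant ratio for general CFL. It was improved to $7.88+\varepsilon$ [16], to $5.83+\varepsilon$ [20], and in 2012 to $5+\varepsilon$ [5]. Recent papers [9, 12] cite the last bound as the best known. LP-based algorithms [3] have reached 9.0927 [15]. The problem inherits the 1.463 hardness of the uncapacitated case [13].

| Setting | Best previous ratio | This paper |
|---|---|---|
| General | $5+\varepsilon$, Bansal, Garg and Gupta [5] | 2.96 |
| Uniform capacities | $3+\varepsilon$, Aggarwal et al. [2] | 2.96 |
| Uniform opening costs | $3+\varepsilon$, Friggstad and Wu [12] | 2.96 |

Friggstad and Wu also show that their multiple-swap local search cannot beat 3, and that it does not improve the known locality gap for general opening costs.

### Our result

**Theorem 1.** *There is a randomized polynomial-time algorithm for metric CFL that always returns a feasible solution and, with probability at least $1-2^{-n}$, returns one of cost at most $2.96\,\mathrm{OPT}$.*

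As in [9, 12], clients have unit demands. This covers splittable demands written in unary. We make no claim for demands written in binary, and we have not optimized the degree of the polynomial, which is large.

### The idea

Cohen-Addad et al. [8], inspired by Filmus and Ward [11], beat the locality gap of 3 for $k$-median by changing the function that local search minimizes. Their potential favors solutions in which clients have a good second facility. A solution without backups is then easy to improve, and a solution with backups has facilities that are cheap to close.

With capacities, a nearby facility is a backup only if it has room, so we reward idle capacity. Opening a facility then earns credit for the load it removes from other facilities, and this pays for the *used* fraction of each open facility. It remains to pay for the *idle* fraction. For that we test closing each facility, and weight the test by its idle fraction. Lemma 5 shows that under exactly these weights the open facilities can back each other up symmetrically, while each optimal facility is opened with total weight at most one.

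We use several other known ideas:

- The price $f_i/u_i$ per client is familiar from soft capacities [14].
- The path decomposition is standard; see [17].
- Symmetric rerouting is a weighted, capacitated form of the permutation of Arya et al. [4].
- Filling the spare capacity of a newly opened facility with profitable clients comes from [2, 5].
- Section 4 adapts continuous greedy [6], its versions with a linear term [10, 19] and with several objectives [7], and pipage rounding [1].

## 2. The algorithm

Write $x^+=\max(x,0)$ and $x^-=\max(-x,0)$. Set
$$a=1.05,\qquad b=\tfrac23,\qquad \eta=1/e,\qquad r_i=f_i/u_i .$$
The *priced cost* of assigning client $j$ to facility $i$ is $d(j,i)+br_i$. Let $C(S)$ be the minimum total priced cost of a feasible assignment to $S$, or $\infty$ if there is none. This is a transportation problem, so it is solvable in polynomial time, and fractional assignments are no cheaper than integral ones. Our potential is
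$$\Phi(S)=a\,f(S)+C(S).$$
If $\sigma$ attains $C(S)$ and has loads $\ell_i$, then
$$\Phi(S)=\sum_j d(j,\sigma(j))+(a+b)f(S)-b\sum_{i\in S}r_i(u_i-\ell_i).$$
The last term is the reward for idle capacity.

There are two moves: open one facility, or close one facility $s\in S$ and open a set $B\subseteq F\setminus S$. We optimize the second move only approximately. To state the guarantee, define the *hub cost* $H_s(B)$ in the same way as $C(S-s+B)$, but with $d(j,t)$ replaced by $d(j,s)+d(s,t)$ for each $t\in B$. The triangle inequality gives $H_s(B)\ge C(S-s+B)$.

**Definition.** A set $S$ with $C(S)<\infty$ is *$(\varepsilon,\tau)$-stable* if the following hold.

**(S1)** For every $t\notin S$, we have $\Phi(S+t)\ge\Phi(S)-\tau$.

**(S2)** For every $s\in S$ and $B\subseteq F\setminus S$,
$$af_s+C(S)\le(1+\varepsilon)\,af(B)+(1-\eta)\,C(S-s+B)+\eta\,H_s(B)+2\tau .$$

Sections 3 and 4 prove the next two theorems.

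**Theorem 2.** *Let $S$ be $(\varepsilon,\tau)$-stable and let $\sigma$ attain $C(S)$. For every solution $(O,\sigma^*)$,*
$$\operatorname{cost}(S,\sigma)\le(2.954+2\varepsilon)\operatorname{cost}(O,\sigma^*)+4m\tau .$$

**Theorem 3.** *Fix $\varepsilon>0$. Suppose that all opening costs, all distances and $1/\tau$ are bounded by a polynomial in $n+m$. Given $S$ with $C(S)<\infty$ and $s\in S$, a randomized polynomial-time algorithm finds a set $S'$ such that, except with exponentially small probability, every $B\subseteq F\setminus S$ satisfies*
$$\Phi(S')\le af(S-s)+(1+\varepsilon)\,af(B)+(1-\eta)\,C(S-s+B)+\eta\,H_s(B)+\tau .$$

**Proof of Theorem 1.** A maximum-flow computation finds a solution of cost zero if one exists. Otherwise, guess the largest single opening cost or client distance paid by an optimal solution, and scale so that it equals 1. Then $1\le\mathrm{OPT}\le n+m$. Delete the facilities of cost above 1, and replace $d$ by the metric $\min\{d,3(n+m)\}$. The optimal solution survives with the same cost.

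Set $\varepsilon=1/1000$ and $\tau=1/(1000m)$, and start with all remaining facilities open. In each iteration, form $S+t$ for every $t\notin S$, and the set $S'$ of Theorem 3 for every $s\in S$. If one of these lowers $\Phi$ by more than $\tau$, move to it. Otherwise stop.

The initial potential is polynomially bounded, so there are polynomially many iterations. By repeating each call to Theorem 3, we can make all calls succeed with probability at least $1-2^{-n}$. The final set is then $(\varepsilon,\tau)$-stable. By Theorem 2 its cost is at most $2.956\,\mathrm{OPT}+0.004\le2.96\,\mathrm{OPT}$. This is below $3(n+m)$, so the solution uses no truncated distance.

We run this for every guess that leaves enough capacity, and return the solution that is cheapest in the original instance. ∎

The reward for idle capacity is essential to Theorem 2. Take all distances zero, $n$ facilities of capacity 1 and cost 1, and one facility of capacity $n$ and cost 2. With $b=0$, the $n$ small facilities would form a stable set of cost $n$.

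## 3. Stable sets are cheap: proof of Theorem 2

### 3.1 Bundles

Let $\ell_i$ and $\ell_i^*$ be the loads of $\sigma$ and $\sigma^*$. Form a directed multigraph on $F$ with an arc $\sigma(j)\to\sigma^*(j)$ for each client $j$. Call $s$ a *source* if $\ell_s>\ell^*_s$, and call $t$ a *sink* if $\ell^*_t>\ell_t$.

Decompose the arcs into cycles (including loops) and simple paths, so that $\ell_s-\ell_s^*$ paths start at each source $s$ and $\ell^*_t-\ell_t$ paths end at each sink $t$. Sources lie in $S$, sinks lie in $O$, and interior vertices of paths lie in $S\cap O$. A sink is *old* if it lies in $S$, and *new* otherwise.

The paths from $s$ to $t$, if there are any, form the *bundle* $(s,t)$. Sums indexed by $s$ or $t$ below range over existing bundles. For each bundle define:

- $y_{st}$, the number of its paths;
- $c_{st}$, the average of $\sum_{j\in P}d(j,\sigma(j))$ over its paths $P$;
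- $o_{st}$, the average of $\sum_{j\in P}d(j,\sigma^*(j))$ over its paths $P$.

Then $\sum_s y_{st}\le u_t$, and the triangle inequality gives $d(s,t)\le c_{st}+o_{st}$. The *gain* of the bundle is
$$g_{st}=c_{st}+br_s-o_{st}-br_t. \tag{1}$$

We build fractional assignments from $\sigma$ by two operations.

**Shifting** $z\le y_{st}$ units along $(s,t)$ moves a fraction $z/y_{st}$ of each client $j$ of the bundle from $\sigma(j)$ to $\sigma^*(j)$. The load of $s$ falls by $z$, the load of $t$ rises by $z$, and all other loads are unchanged. The priced cost changes by $-zg_{st}$. Different bundles have disjoint clients, so their shifts can be combined. Shifts never raise the load of a sink $t$ above $\ell^*_t\le u_t$.

**Forwarding** takes $z$ units that have been shifted to a new sink $t$ and reassigns them to a source $s'$, where $(s',t)$ is a bundle. The priced cost rises by at most
$$z\,\bigl(d(t,s')+br_{s'}-br_t\bigr)\le z\,(g_{s't}+2o_{s't}).$$

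Define the weights
$$w_s=1-\ell_s/u_s\quad(s\in S\setminus O),\qquad w_s=0\quad(s\in S\cap O),\qquad \rho_s=1-w_s .$$
Every source has $\rho_s>0$. For a new sink $t$ put
$$G_t=\sum_s y_{st}\,g_{st}^+,\qquad \varphi_t=af_t+\tau,\qquad \Delta_t=(\varphi_t-G_t)/u_t .$$

**Lemma 4.**

(a) *On each cycle, $\sum_j d(j,\sigma(j))\le\sum_j d(j,\sigma^*(j))$.*

(b) *If $t$ is old, then $g_{st}\le0$.*

(c) *If $t$ is new, then $G_t\le\varphi_t$, so $\Delta_t\ge0$.*

(d) *If $t$ is new, $(s,t)$ and $(s',t)$ are bundles, and $w_{s'}>0$, then $g_{st}\le g_{s't}+2o_{s't}$.*

(e) *If $t$ is new, $(s,t)$ is a bundle, and $w_s>0$, then $ar_t\le g_{st}^++2o_{st}+\Delta_t$.*

*Proof.* Parts (a), (b) and (d) hold because $\sigma$ attains $C(S)$. For (a), reassign the clients of the cycle according to $\sigma^*$; loads and total prices do not change. For (b), shift one unit along $(s,t)$. For (d), shift one unit along $(s,t)$ and forward it to $s'$, which has a free slot.

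For (c), open $t$ and fully shift every bundle into $t$ that has positive gain. This gives $\Phi(S+t)\le\Phi(S)+af_t-G_t$. Now apply (S1).

For (e), part (d) shows that every bundle into $t$ has gain at most $g^+_{st}+2o_{st}$. Hence $G_t/u_t\le g_{st}^++2o_{st}$. Finally, $ar_t\le\varphi_t/u_t=G_t/u_t+\Delta_t$. ∎

### 3.2 Symmetric backups

For a new sink $t$, let $N_t$ be the set of $s$ such that $(s,t)$ is a bundle and $w_s>0$. When we close $s\in N_t$, we will forward $z^t_{ss'}$ units of its bundle to each other $s'\in N_t$. We will open $t$ only if some units are left over.

**Lemma 5.** *For each new sink $t$ there are numbers $z^t_{ss'}\ge0$, for distinct $s,s'\in N_t$, such that the leftovers $x_{st}=y_{st}-\sum_{s'}z^t_{ss'}$ are nonnegative and*

(i) $w_s\,z^t_{ss'}=w_{s'}\,z^t_{s's}$;

(ii) $z^t_{ss'}\le y_{s't}\,w_{s'}/\rho_{s'}$;

(iii) $\sum_{s\in N_t:\,x_{st}>0}w_s\le1$.

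*Proof.* Let $k_s=y_{st}/\rho_s$. Choose symmetric numbers $\mu_{ss'}=\mu_{s's}$ of maximum total, subject to
$$0\le\mu_{ss'}\le\min(k_s,k_{s'}),\qquad \sum_{s'\ne s}w_{s'}\mu_{ss'}\le y_{st}\quad\text{for all }s\in N_t .$$
Put $z^t_{ss'}=w_{s'}\mu_{ss'}$. Nonnegativity of the leftovers, (i) and (ii) are immediate.

Let $U=\{s:x_{st}>0\}$, and suppose it is nonempty. By maximality, $\mu_{ss'}=\min(k_s,k_{s'})$ for all distinct $s,s'\in U$. Take $s\in U$ with the smallest $k_s$. Then
$$\rho_sk_s=y_{st}>k_s\sum_{s'\in U-s}w_{s'} .$$
Therefore $\sum_{s'\in U}w_{s'}<\rho_s+w_s=1$. ∎

For $s\in N_t$ define
$$Q_{st}=\sum_{s'}z^t_{ss'}\,(g_{s't}+2o_{s't}-g_{st}).$$
This bounds the cost of shifting $y_{st}-x_{st}$ units along $(s,t)$ and forwarding them according to $z^t$. Lemma 4(d) gives $Q_{st}\ge0$. By the symmetry (i), the gains cancel in the weighted sum:
$$\sum_{s\in N_t}w_sQ_{st}=\sum_{s\in N_t}2w_s\,(y_{st}-x_{st})\,o_{st}. \tag{2}$$

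### 3.3 Closing one facility

Put $h_{st}=(1-\eta)\,g_{st}^-+\eta\,(2c_{st}-g_{st})$.

**Lemma 6.** *Let $w_s>0$, and let $B_s$ be the set of new sinks $t$ with $x_{st}>0$. Then*
$$af_s\le 2\tau+\varepsilon af(B_s)-\sum_{t\text{ old}}y_{st}g_{st}+\sum_{t\text{ new}}Q_{st}+\sum_{t\in B_s}\Bigl(af_t-(1-\eta)G_t+x_{st}h_{st}\Bigr).$$

*Proof.* Since $s\notin O$, we have $\ell_s=\sum_t y_{st}$. Write
$$W=C(S)-\sum_{t\text{ old}}y_{st}g_{st}+\sum_{t\text{ new}}Q_{st}.$$
We construct two fractional assignments to $S-s+B_s$. In both, the total amount forwarded to a facility $s'$ is at most
$$\sum_t z^t_{ss'}\le \ell_{s'}\,w_{s'}/\rho_{s'}=u_{s'}-\ell_{s'}$$
by Lemma 5(ii). So both assignments respect all capacities.

*The hub assignment.* For each old $t$, shift $(s,t)$ fully. For each new $t$, shift $y_{st}-x_{st}$ units along $(s,t)$ and forward them according to $z^t$. The priced cost is now at most $W$, and $\sum_{t\in B_s}x_{st}$ units remain at $s$.

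Move $x_{st}$ of these units to each $t\in B_s$. In the hub cost, each such unit adds $d(s,t)+br_t-br_s$, which is at most $2c_{st}-g_{st}$ by (1). Thus
$$H_s(B_s)\le W+\sum_{t\in B_s}x_{st}\,(2c_{st}-g_{st}). \tag{3}$$

*The direct assignment.* Fully shift every bundle out of $s$, which empties $s$. For each $t\in B_s$, also fully shift every other bundle into $t$ that has positive gain. Then treat each new sink $t$ that has a bundle from $s$ as follows.

- If $t\notin B_s$, forward according to $z^t$. This empties $t$. The total change due to $t$ is at most $Q_{st}$.
- If $t\in B_s$ and $g_{st}\le0$, forward according to $z^t$. The total change due to $t$ is at most $Q_{st}+x_{st}g_{st}^--G_t$.
- If $t\in B_s$ and $g_{st}>0$, forward nothing. The total change due to $t$ is $-G_t$, which is again at most $Q_{st}+x_{st}g_{st}^--G_t$.

Thus
$$C(S-s+B_s)\le W+\sum_{t\in B_s}\bigl(x_{st}g_{st}^--G_t\bigr). \tag{4}$$
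Substituting (3) and (4) into (S2) proves the lemma. ∎

### 3.4 The charge per path

Set
$$\lambda=0.977,\qquad \delta=a\lambda-1=0.02585,\qquad R=1+2\lambda=2.954,\qquad \nu=\lambda\eta\in[0.35,\,0.36].$$
For a source $s$, let $\tilde r_s=r_s\,(1-\delta w_s/\rho_s)$. This is at most $r_s$ and may be negative.

**Lemma 7.** *Fix a bundle $(s,t)$, and write $c,o,g,h,w,\rho$ for $c_{st},o_{st},g_{st},h_{st},w_s,\rho_s$.*

(a) *If $t$ is old, then $\;c+\tilde r_s-\lambda wg\le r_t+Ro$.*

(b) *If $t$ is new, then $\;c+\tilde r_s+2\lambda wo\le1.5\,g^++r_t+Ro$.*

(c) *If $t$ is new and $w>0$, then $\;c+\tilde r_s+\lambda wh\le1.5\,g^++r_t+Ro+0.14\,\Delta_t$.*

*Proof.* By (1), $c+br_s=g+br_t+o$. Since $1.5\,b=1$,
$$c+r_s\le1.5\,(c+br_s)=1.5\,g+r_t+1.5\,o. \tag{5}$$

(a) This follows from (5), because $g\le0$ by Lemma 4(b) and $\lambda w\le1.5$.

(b) Let $\theta=\max\{1,\;1.5(1-\delta w/\rho)\}$, which lies in $[1,1.5]$. Then
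$$c+\tilde r_s\le\theta\,(c+br_s)=\theta\,(g+br_t+o)\le1.5\,g^++r_t+\theta o .$$
It remains to show that $\theta+2\lambda w\le R$. This is clear if $\theta=1$. Otherwise, $w=1-\rho$ and the AM–GM inequality give
$$\theta+2\lambda w=2\lambda+1.5(1+\delta)-\Bigl(\frac{1.5\,\delta}{\rho}+2\lambda\rho\Bigr)\le2\lambda+1.5(1+\delta)-2\sqrt{3\lambda\delta}.$$
Here $1.5(1+\delta)<1.54$ and $2\sqrt{3\lambda\delta}>0.55$, so the right side is less than $2\lambda+1=R$.

(c) The left side is at most $(1-w)(c+r_s)+w\,(c+r_s+\lambda h)$. It therefore suffices to bound both brackets by the right side. The first is bounded by (5). For the second, use $(1+2\nu)b\ge1$:
$$\begin{aligned}
c+r_s+\lambda h&=(1+2\nu)c+r_s-\nu g+(\lambda-\nu)g^-\\
&\le(1+2\nu)(g+br_t+o)-\nu g+(\lambda-\nu)g^-\\
&=(1+\nu)g+(\lambda-\nu)g^-+(1+2\nu)(br_t+o)\\
&\le1.36\,g^++1.147\,r_t+1.72\,o .
\end{aligned}$$
The last step uses $\lambda-\nu\le1+\nu$ and $\nu\le0.36$. By Lemma 4(e),
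$$0.147\,r_t=0.14\,ar_t\le0.14\,(g^++2o+\Delta_t).$$
Hence $c+r_s+\lambda h\le1.5\,g^++r_t+2o+0.14\,\Delta_t$. ∎

### 3.5 Summing the charges

Let $s\in S\setminus O$. If $\ell_s>0$, then $\sum_t y_{st}\tilde r_s=\ell_s\tilde r_s=(\rho_s-\delta w_s)f_s$, and so
$$f_s=\lambda w_s\,af_s+\sum_t y_{st}\tilde r_s .$$
If $\ell_s=0$, then $w_s=1$ and $f_s\le\lambda w_s\,af_s$. Sources in $S\cap O$ have $\tilde r_s=r_s\ge0$.

Let $X$ be the total distance paid under $\sigma^*$ by the clients on cycles. These observations and Lemma 4(a) give
$$\operatorname{cost}(S,\sigma)\le f(S\cap O)+X+\sum_{(s,t)}y_{st}\,(c_{st}+\tilde r_s)+\lambda\sum_{s:\,w_s>0}w_s\,af_s .$$

Bound each $af_s$ by Lemma 6. By Lemma 5(iii), $\sum_s w_sf(B_s)\le f(O)$. So the terms $2\tau+\varepsilon af(B_s)$ contribute at most $2m\tau+2\varepsilon f(O)$ in total. We group the other terms of the last two sums by their sink.

**An old sink $t$** receives $\sum_s y_{st}(c_{st}+\tilde r_s-\lambda w_sg_{st})$. By Lemma 7(a) and $\sum_s y_{st}\le u_t$, this is at most
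$$f_t+R\sum_s y_{st}o_{st}.$$

**A new sink $t$** receives the following amount, where we use (2) and set $x_{st}=0$ when $w_s=0$:
$$\begin{aligned}
&\sum_s(y_{st}-x_{st})\,(c_{st}+\tilde r_s+2\lambda w_so_{st})+\sum_s x_{st}\,(c_{st}+\tilde r_s+\lambda w_sh_{st})\\
&\qquad+\lambda\Bigl(\sum_{s:\,x_{st}>0}w_s\Bigr)\bigl(af_t-(1-\eta)G_t\bigr).
\end{aligned}$$
Bound the first two sums by Lemma 7(b) and (c). For the last term, use Lemma 5(iii), $af_t\le\varphi_t$ and $\varphi_t-(1-\eta)G_t\ge0$. The amount is at most
$$f_t+R\sum_s y_{st}o_{st}+\Bigl[1.5\,G_t+0.14\,(\varphi_t-G_t)+\lambda\bigl(\varphi_t-(1-\eta)G_t\bigr)\Bigr].$$
The bracket is increasing in $G_t$, and $G_t\le\varphi_t$. So the bracket is at most $(1.5+\nu)\varphi_t\le1.86\,\varphi_t$. Since $1+1.86\,a=2.953$, the new sink receives at most
$$2.953\,f_t+R\sum_s y_{st}o_{st}+2\tau .$$

Altogether, the opening cost of a facility in $S\cap O$ is charged at most twice, and that of a facility in $O\setminus S$ at most $2.953$ times. Also, $X+\sum_{(s,t)}y_{st}o_{st}=\sum_j d(j,\sigma^*(j))$. Therefore
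$$\operatorname{cost}(S,\sigma)\le(2.953+2\varepsilon)f(O)+2.954\sum_j d(j,\sigma^*(j))+4m\tau ,$$
which proves Theorem 2. ∎

## 4. Finding a closing move: proof of Theorem 3

We replace the requirement that $s$ be emptied by a price $\pi$. For each price, the resulting objective is a linear function of $B$ minus a monotone submodular one. We optimize for all prices at once, and then round.

Fix $S$ and $s$, and let $P=\Phi(S)$. All function values in this section are polynomially bounded. The notation of Section 3 is no longer in use.

### 4.1 Pricing the hub

For $t\notin S$ let $p_t=d(s,t)+br_t\ge0$. A *relaxed solution* for $B\subseteq F\setminus S$ has two parts.

- It assigns each client $j$ fractionally, either to $S-s+B$ at the priced costs, or to an uncapacitated hub at cost $d(j,s)$.
- It reserves $z_t\ge0$ units at each $t\in B$, at cost $p_tz_t$.

Assigned and reserved units together must respect the capacities. The *excess* is the load of the hub minus $\sum_t z_t$. For $\pi\in[0,P]$, let $K_\pi(B)$ be the minimum of $\text{cost}+\pi\cdot\text{excess}$ over relaxed solutions. As a function of $\pi$, it is concave, piecewise linear and $nm$-Lipschitz.

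Let $q_t=(\pi-p_t)^+$. For a fixed assignment, the best reservation at $t$ contributes $-q_t\,(u_t-\text{load of }t)$. Hence
$$K_\pi(B)=M_\pi(B)-J_\pi(B),\qquad J_\pi(B)=\sum_{t\in B}u_tq_t .$$
Here $M_\pi(B)$ is the minimum cost of assigning the clients when each unit at the hub pays an extra $\pi$ and each unit at $t\in B$ pays an extra $q_t$.

**Lemma 8.**

(a) *$M_\pi$ is nonincreasing and supermodular in $B$. In particular, $K_\pi$ is nonincreasing in $B$.*

(b) *$K_\pi(B)\le C(S-s+B)$, and $M_\pi(\emptyset)-J_\pi(B)\le H_s(B)$.*

(c) *$\max_{\pi\in[0,P]}K_\pi(B)\ge\min\{C(S-s+B),\,P\}$.*

*Proof.* (a) We use a classical fact [18]. In a weighted bipartite graph, the maximum weight of a matching whose right endpoints lie in a set $Y$ is a monotone submodular function of $Y$.

Split each facility into unit slots. Give each client–slot pair a weight equal to its saving over the hub. Then $M_\pi(B)$ equals $\sum_j(d(j,s)+\pi)$ minus the maximum weight of a matching into the slots of $S-s+B$. The claim follows.

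(b) An assignment attaining $C(S-s+B)$ pays at most $J_\pi(B)$ in extra charges. This gives the first inequality.

For the second, take an assignment attaining $H_s(B)$ and move all clients of $B$ to the hub. A client moved from $t$ changes its cost by $\pi-p_t\le q_t$, and there are at most $u_t$ such clients.

(c) By the minimax theorem, the left side is the minimum of $\text{cost}+P\cdot\text{excess}^+$ over relaxed solutions. Since $p_t\ge0$, we may reduce reservations until the excess is nonnegative. The problem is then a minimum-cost flow in which the hub has an arc of cost $p_t$ to each $t\in B$ and an overflow arc of cost $P$.

Take an integral optimum. If its excess is positive, its value is at least $P$. Otherwise, match the clients at the hub to the reserved slots. By the triangle inequality, this gives an assignment to $S-s+B$ of no greater priced cost. ∎

By Lemma 8(c) and $P=\Phi(S)$, every $B$ satisfies
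$$\min\{\Phi(S),\,\Phi(S-s+B)\}\le af(S-s)+af(B)+\max_\pi K_\pi(B). \tag{6}$$
The algorithm generates polynomially many candidate sets $B$. It returns the set of least potential among $S$ and the sets $S-s+B$.

For the analysis, fix $B^*\subseteq F\setminus S$ such that $C^*=C(S-s+B^*)$ is finite; otherwise there is nothing to prove. Put
$$H^*=H_s(B^*)\ge C^*,\qquad T=af(B^*)+(1-\eta)C^*+\eta H^* .$$
We must show that the output has potential at most $af(S-s)+T+\varepsilon af(B^*)+\tau$.

### 4.2 Enumeration and sampling

Let $k=\lceil2/\varepsilon\rceil$. Every subset of $F\setminus S$ of size at most $k$ is a candidate. This settles the case $|B^*|\le k$.

For each $B_0\subseteq F\setminus S$ of size $k$, we generate one more candidate as described below. Let $E$ be the set of facilities outside $S\cup B_0$ whose opening cost is at most $\min_{t\in B_0}f_t$. We analyze the run in which $B_0$ consists of the $k$ most expensive facilities of $B^*$. Let $v^*\in\{0,1\}^E$ be the indicator vector of $B^*\setminus B_0$.

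For $y\in[0,1]^E$, let $B(y)$ contain $B_0$, and contain each $t\in E$ independently with probability $y_t$. Define
$$L_\pi(y)=\mathbb E\bigl[af(B(y))+K_\pi(B(y))\bigr],\qquad V(y)=\max_{\pi\in[0,P]}L_\pi(y).$$
Then $L_\pi=A_\pi-\Gamma_\pi$, where
$$A_\pi(y)=M_\pi(B_0)+\mathbb E\bigl[af(B(y))-J_\pi(B(y))\bigr],\qquad \Gamma_\pi(y)=\mathbb E\bigl[M_\pi(B_0)-M_\pi(B(y))\bigr].$$

The function $A_\pi$ is affine. By Lemma 8(a), $\Gamma_\pi$ is the multilinear extension of a monotone submodular function $\gamma$ on $E$ with $\gamma(\emptyset)=0$. Its mixed second derivatives are therefore nonpositive. Also, every $Y\subseteq E$ satisfies
$$\gamma(B^*\setminus B_0)\le\gamma(Y)+\sum_{t\in B^*\setminus B_0}\bigl(\gamma(Y+t)-\gamma(Y-t)\bigr).$$
Taking expectations gives
$$\Gamma_\pi(v^*)\le\Gamma_\pi(y)+\nabla\Gamma_\pi(y)\cdot v^* . \tag{7}$$

Lemma 8(b) and $M_\pi(B_0)\le M_\pi(\emptyset)$ give $A_\pi(v^*)\le af(B^*)+H^*$ and $A_\pi(v^*)-\Gamma_\pi(v^*)\le af(B^*)+C^*$. Hence, for all $\pi$ and all $\theta\in[0,1]$,
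$$A_\pi(v^*)-\theta\,\Gamma_\pi(v^*)\le af(B^*)+\theta C^*+(1-\theta)H^* . \tag{8}$$

Let $\xi$ be a sufficiently small constant multiple of $\tau/m$. Let $\Pi$ be a grid on $[0,P]$ with spacing at most $\xi/(nm)$. It has polynomial size, and maximizing $L_\pi(y)$ over $\Pi$ gives $V(y)$ to within $\xi$.

The values and partial derivatives of $\Gamma_\pi$ are expectations of polynomially bounded quantities, each computable by minimum-cost flow. By Hoeffding's inequality, polynomially many samples estimate any one of them to within $\xi/(m+1)$, except with exponentially small probability. We make polynomially many estimates and assume from now on that all are accurate. This event does not depend on $B^*$.

### 4.3 A fractional solution

**Lemma 9.** *We can find $y\in[0,1]^E$ with $V(y)\le T+O(\xi)$ in polynomial time.*

*Proof.* Let $Z$ be a polynomial upper bound on all values of $\Gamma_\pi$, and let $N\ge m^2Z/\xi$ be a polynomially bounded integer. Put $\theta_i=(1-1/N)^{N-i}$ and $y^0=0$.

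For $i=0,\dots,N-1$, consider the affine functions
$$\Psi^i_\pi(v)=A_\pi(v)-\theta_{i+1}\bigl(\Gamma_\pi(y^i)+\nabla\Gamma_\pi(y^i)\cdot v\bigr),\qquad\pi\in\Pi .$$
By linear programming with the estimated coefficients, find $v^i\in[0,1]^E$ that minimizes $\max_{\pi\in\Pi}\Psi_\pi^i(v)$ to within $O(\xi)$. Set $y^{i+1}=y^i+v^i/N$.

Comparing $v^i$ with $v^*$ and using (7) and (8), we get for every $\pi\in\Pi$
$$\Psi^i_\pi(v^i)\le af(B^*)+\theta_{i+1}C^*+(1-\theta_{i+1})H^*+O(\xi). \tag{9}$$

We have $\theta_{i+1}-\theta_i=\theta_{i+1}/N$, and the second derivatives of $\Gamma_\pi$ are $O(Z)$. Taylor's theorem therefore gives
$$\theta_{i+1}\Gamma_\pi(y^{i+1})-\theta_i\Gamma_\pi(y^i)\ge\frac{\theta_{i+1}}N\bigl(\Gamma_\pi(y^i)+\nabla\Gamma_\pi(y^i)\cdot v^i\bigr)-O\!\left(\frac{m^2Z}{N^2}\right).$$
Sum over $i$, and use $\theta_N=1$, $\Gamma_\pi(0)=0$ and $A_\pi(y^N)=\frac1N\sum_iA_\pi(v^i)$. This yields
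$$L_\pi(y^N)\le\frac1N\sum_{i=0}^{N-1}\Psi^i_\pi(v^i)+O(\xi).$$

Finally, $\frac1N\sum_i\theta_{i+1}=1-(1-1/N)^N\ge1-\eta$, and $C^*\le H^*$. So (9) gives $L_\pi(y^N)\le T+O(\xi)$ for every $\pi\in\Pi$. ∎

### 4.4 Rounding for all prices at once

Ordinary pipage rounding handles one objective. The next lemma handles the maximum over all prices, using the fact that the objectives form a concave one-parameter family.

**Lemma 10.** *Fix all but three coordinates of $y$. The minimum of $V$ over the resulting cube $[0,1]^3$ is attained on the boundary of the cube.*

*Proof.* Take a minimizer $\bar y$ of largest Euclidean norm, and suppose that it is interior.

On the cube, $L_\pi(y)$ is a convex combination of its values at the eight corners, with coefficients that do not depend on $\pi$. Each corner value is concave and piecewise linear in $\pi$. Let $\Pi^*$ consist of $0$, $P$ and all breakpoints of these eight functions. It is finite, and $V(y)=\max_{\pi\in\Pi^*}L_\pi(y)$ on the whole cube.

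The maximizers of $\pi\mapsto L_\pi(\bar y)$ form an interval $[\pi_1,\pi_2]$, possibly a single point, with endpoints in $\Pi^*$. At $\bar y$ all eight coefficients are positive. A positive combination of concave functions is constant on an interval only if each of them is affine there. Thus $L_\pi(y)$ is affine in $\pi\in[\pi_1,\pi_2]$ for every $y$ in the cube.

The prices in $\Pi^*$ outside this interval are strictly suboptimal at $\bar y$, and hence also near $\bar y$. It follows that
$$V=\max(L_{\pi_1},L_{\pi_2})\quad\text{near }\bar y .$$

Let $\omega=\nabla L_{\pi_2}(\bar y)-\nabla L_{\pi_1}(\bar y)\in\mathbb R^3$. Two of its three coordinates, say $i$ and $j$, satisfy $\omega_i\omega_j\ge0$. So there is a nonzero vector $v$ supported on $\{i,j\}$ with $\omega\cdot v=0$ and $v_iv_j\le0$.

Let $\kappa$ be the common derivative of $L_{\pi_1}$ and $L_{\pi_2}$ along $v$ at $\bar y$. By multilinearity and $\partial_i\partial_jL_\pi\ge0$, both $\pi\in\{\pi_1,\pi_2\}$ satisfy
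$$L_\pi(\bar y+\alpha v)=V(\bar y)+\alpha\kappa+\alpha^2v_iv_j\,\partial_i\partial_jL_\pi(\bar y)\le V(\bar y)+\alpha\kappa .$$
Minimality of $\bar y$ forces $\kappa=0$. Then $\bar y+\alpha v$ and $\bar y-\alpha v$ are both minimizers for small $\alpha>0$. One of them has larger norm than $\bar y$, a contradiction. ∎

**Proof of Theorem 3.** Start from the point given by Lemma 9. While at least three coordinates are fractional, pick three of them. Estimate $V$ on a grid on the boundary of their cube, and move to the best grid point. The function $V$ has a polynomial Lipschitz constant. So by Lemma 10, a grid of polynomial size ensures that $V$ rises by only $O(\xi)$.

Each step makes at least one more coordinate integral. We therefore end with a point $y$ that has at most two fractional coordinates and satisfies $V(y)\le T+O(m\xi)\le T+\tau$.

The candidate is $\hat B=B_0\cup\{t:y_t>0\}$. Every outcome of $B(y)$ is a subset of $\hat B$ that omits at most two facilities, each of opening cost at most $f(B_0)/k$. Since $K_\pi$ is nonincreasing,
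$$af(\hat B)+\max_\pi K_\pi(\hat B)\le V(y)+\frac{2a\,f(B_0)}{k}\le T+\varepsilon af(B^*)+\tau .$$
Together with (6), this proves Theorem 3 and completes the proof of Theorem 1. ∎
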